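\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand\lm{\lambda}
\newcommand\Lm{\Lambda}
\newcommand\eps{\varepsilon}
\newcommand\E{\mathcal E}
\DeclareMathOperator{\dist}{dist}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}
\begin{center}
{\LARGE\bf Exponential sums on arbitrary curves,\\[2pt]
divided differences and Macintyre's conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\centerline{Abstract}
\noindent
We estimate sums of exponentials $e^{\lm_nz}$ through their values on a
plane curve. The exponents lie in a sector and satisfy
$\sum1/|\lm_n|<\infty$; they need not be separated, and the curve need not
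have any regularity. It follows that such exponentials are incomplete on
every arc. It also follows that a nonconstant entire function with
Fej\'er gaps is unbounded on every path going to infinity, as A.~J.~Macintyre
conjectured in 1952.
\end{quotation}

\section{Introduction}

Sums of exponentials with sparse exponents occur in M\"untz approximation,
in the theory of Dirichlet series and, after a change of variable, in the
value distribution of gap power series. In each of these subjects one
needs to know on which sets such a sum can be small without having small
coefficients. For entire functions
\begin{equation}\label{f}
f(z)=a_0+\sum_{n\ge1}a_nz^{\lm_n},\qquad 0<\lm_1<\lm_2<\dots,
\end{equation}
the natural hypothesis is the Fej\'er gap condition
\begin{equation}\label{fejer}
\sum_n 1/\lm_n<\infty .
\end{equation}
It implies, for instance, that a nonconstant $f$ has no finite deficient
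value \cite{Murai}. For a ray the question was answered by Macintyre
\cite{Mac}.

\begin{theorem}\label{mac}
Let $\{\lm_n\}$ be an increasing sequence of positive integers. All
nonconstant entire functions of the form \eqref{f} are unbounded on the
positive real axis if and only if \eqref{fejer} holds.
\end{theorem}

Macintyre conjectured that the ray can be replaced by any curve going to
infinity. In particular, $f$ should have no finite asymptotic value; this
is Problem 2.11(a) in Hayman's collection \cite{HL}. A companion
conjecture of J.~Korevaar says that under \eqref{fejer} the exponentials
$e^{\lm_nz}$ fail to span $C(\gamma)$, whatever the arc $\gamma$ is (see
\cite{KD,Kor}).

The known results restrict either the curve or the sequence.
Incompleteness has been proved for analytic and for piecewise smooth arcs
\cite{MS,KD2} and for curves of bounded slope \cite{Z}. For arbitrary
curves, Macintyre's conjecture was proved by T.~K\"ovari \cite{Kov} when
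$\lm_n>n(\log n)^{2+\eps}$ and by A.~I.~Pavlov \cite{Pav} when $\lm_n/n$
increases. Korevaar and M.~Dixon \cite{KD} proved both conjectures for the
so-called interpolation sequences, which were then described by
B.~Berndtsson \cite{B}. This class contains the sequences of integers with
$\sum(\log\log\lm_n)/\lm_n<\infty$, but not all those satisfying
\eqref{fejer}. Related growth estimates on curves are given in \cite{G}. To
our knowledge, both conjectures have remained open in general.

The difficulty comes from close exponents. The interpolation method
recovers a single coefficient from the values of the sum near the curve.
For a block of $m$ consecutive integers near $R$ this costs a factor of
about $(R/m)^m$, whereas \eqref{fejer} only allows one to lose $e^{Cm}$. A
similar difficulty in the theory of Riesz bases was overcome by
S.~A.~Avdonin and S.~A.~Ivanov \cite{AI}, who built on work of V.~Vasyunin
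and D.~Ullrich. They split the spectrum into groups and replace the
exponentials of each group by their divided differences. An integral
representation then gives bounds which do not depend on the distances
inside the group.

Here we apply this idea to curves and prove both conjectures. We expand the
sum in divided differences, one group at a time, and do not isolate any
coefficient until the main inequality has been proved. That inequality
(Theorem \ref{main}) holds for complex and multiple exponents, and its
constant is the same for all curves crossing a given strip. For the
functions \eqref{f} it gives more than was conjectured: the maximum of
$|f|$ on the circle $|z|=r$ is at most a constant times its maximum on any
curve joining this circle to the circle $|z|=2r$.

\begin{remark}
The expansion in Theorem \ref{dd}(i) is classical; compare \cite{HW}. The
induction over nested strips in subsection \ref{pmain} is modelled on
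Y.~Domar's argument \cite{Dom}, and Lemma \ref{decay} uses S.~Agmon's
method of exponential weights \cite{Ag}.
\end{remark}

\begin{remark}
Part (b) of the same problem in \cite{HL} concerns the minimum modulus on
circles. We make no claim about it.
\end{remark}

\section{Main Results}

Let $\Lm=\{\lm_n\}_{n\ge1}$ be a sequence of nonzero complex numbers,
ordered by nondecreasing modulus, such that
\begin{equation}\label{Lm}
|\arg\lm_n|\le\alpha<\pi/2,\qquad \sum_n1/|\lm_n|<\infty .
\end{equation}
Repetitions are allowed. Denote by $\E(\Lm)$ the linear span of the
functions $z^pe^{\lm_nz}$, where $p\ge0$ is less than the multiplicity of
$\lm_n$. To $P\in\E(\Lm)$ we attach the functions
$$
F_0:=P,\qquad F_n:=F_{n-1}-F_{n-1}'/\lm_n .
$$
They vanish identically for all large $n$. We write $D_z(r)$ for the open
disk with center $z$ and radius $r$. A continuum is a compact connected
set.

\subsection{Splitting of the spectrum}\label{split}

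Let $N(R):=\sum_{|\lm_n|\le R}\log(R/|\lm_n|)$ and fix $H\ge2$. For
$l=0,1,\dots$ define $R_l$ by $N(eR_l)=H^l$, and put
$$
n_l:=\#\{n:|\lm_n|\le R_l\},\qquad \eps_l:=\frac{H^l}{R_l},\qquad
\tilde\eps_l:=\sum_{j\ge0}\frac{\eps_j}{(1+|j-l|)^{3/2}} .
$$
Our groups are the sets $\{\lm_n: n_{l-1}<n\le n_l\}$. Some of them may be
empty.

\begin{lemma}\label{groups}
We have $n_l+N(R_l)\le H^l$, $\ \tilde\eps_{l+1}\le3\tilde\eps_l$, and
$\sum_l\tilde\eps_l<\infty$.
\end{lemma}

\begin{proof}
The first two assertions follow from the definitions. Since
$N(eR)\ge\frac12\sum_{R_l\le R}H^l$, we have
$$
\frac12\sum_l\eps_l\le\int_0^\infty\frac{N(eR)}{R^2}\,dR
=e\sum_n\frac1{|\lm_n|}<\infty .
$$
The sequence $\{\tilde\eps_l\}$ is the convolution of $\{\eps_l\}$ with a
summable sequence, so it is summable too.
\end{proof}

\subsection{Divided differences}

\begin{definition}
For complex $\mu_0,\dots,\mu_p$, not necessarily distinct, put
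\begin{equation}\label{simplex}
[\mu_0,\dots,\mu_p](\tau):=\tau^p\int
e^{-\tau(s_0\mu_0+\dots+s_p\mu_p)}\,ds_1\dots ds_p ,
\end{equation}
where the integral is over the simplex $s_i\ge0$, $s_0+\dots+s_p=1$.
\end{definition}

Up to the sign $(-1)^p$, this is the generalized divided difference of
$\mu\mapsto e^{-\mu\tau}$. It is also the convolution of the functions
$e^{-\mu_0\tau},\dots,e^{-\mu_p\tau}$, where
$(f*g)(\tau)=\int_0^\tau f(s)g(\tau-s)\,ds$.

Set $\beta:=(\pi/2-\alpha)/2$ and $\kappa:=\cos(\alpha+\beta)$. We call an
oriented polygonal line {\it gentle} if each of its edges makes an angle of
at most $\beta$ with the positive real direction.

\begin{theorem}\label{dd}
Let $P\in\E(\Lm)$ and $0\le n<n'$.

{\rm(i)} For all $z$ and $z_1$,
\begin{align*}
F_n(z)={}&\sum_{i=n}^{n'-1}\lm_{n+1}\cdots\lm_i\,
[\lm_{n+1},\dots,\lm_{i+1}](z_1-z)\,F_i(z_1)\\
&+\lm_{n+1}\cdots\lm_{n'}\int_z^{z_1}
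[\lm_{n+1},\dots,\lm_{n'}](w-z)\,F_{n'}(w)\,dw .
\end{align*}

{\rm(ii)} If a gentle line $\Gamma$ leads from $z$ to $z_1$, and
$t:=\Re(z_1-z)$, then
$$
|F_n(z)|\le\Big(\frac2{\kappa^2}\Big)^{n'-n}
\Big(e^{-\kappa|\lm_{n+1}|t/2}\max_{n\le i<n'}|F_i(z_1)|
+\max_\Gamma|F_{n'}|\Big).
$$

{\rm(iii)} If $\log|P|\le L$ in $D_z(t)$ and $n\le n_l$, then
$$
\log|F_n(z)|\le L+H^l\log(e+\eps_l/t).
$$
\end{theorem}

The distances between the exponents do not enter these estimates.

\subsection{Exponential sums on curves}

\begin{theorem}\label{main}
Let $\Lm$ satisfy \eqref{Lm} and let $\delta>0$. There is a constant
$C=C(\Lm,\delta)$ with the following property. If a continuum $K$ meets
both half-planes $\Im z\ge\delta$ and $\Im z\le-\delta$, and $x_K$ is its
leftmost real point, then
$$
\sup_{x\le x_K}|P(x)|\le C\max_K|P|\qquad\mbox{for all }P\in\E(\Lm).
$$
\end{theorem}

When the exponents are distinct, put
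$$
\Pi_\nu:=\prod_{n\ne\nu}\frac{|\lm_n-\lm_\nu|}{|\lm_n|+|\lm_\nu|+2}.
$$
This number is positive by \eqref{Lm}. The next theorem contains Korevaar's
conjecture.

\begin{theorem}\label{arc}
Let $\Lm$ satisfy \eqref{Lm} and consist of distinct points, and let $d>0$.
There is a constant $C=C(\Lm,d)$ such that
\begin{equation}\label{coef}
|a_\nu e^{\lm_\nu w}|\le
C\,\Pi_\nu^{-1}(1+|\lm_\nu|)^{1/2}e^{d|\lm_\nu|/2}\max_K|P|
\end{equation}
for every finite sum $P=\sum a_ne^{\lm_nz}$, every $\nu$, every continuum
$K$ of diameter at least $d$, and every $w\in K$. In particular, the family
$\{e^{\lm_nz}\}$ is minimal and incomplete in $C(K)$ for every continuum
$K$ with more than one point.
\end{theorem}

\subsection{Application to power series with gaps}

We first derive Macintyre's conjecture from Theorem \ref{arc}. Let
$M(r,f):=\max_{|z|=r}|f(z)|$.

\begin{theorem}\label{gap}
Let $\Lm$ be an increasing sequence of positive integers satisfying
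\eqref{fejer}, and let $q>1$. There is a constant $C=C(\Lm,q)$ such that
$$
M(r,f)\le C\max_\gamma|f|
$$
for every entire function \eqref{f}, every $r>0$, and every curve $\gamma$
joining the circles $|z|=r$ and $|z|=qr$. Consequently, a nonconstant $f$
is unbounded on every curve going to infinity and has no finite asymptotic
value.
\end{theorem}

By Theorem \ref{mac}, condition \eqref{fejer} cannot be weakened here.

\begin{proof}
We may assume that $\gamma$ lies in the annulus $r\le|z|\le qr$. Replacing
$f$ by $zf$, and $\Lm$ by $\{1\}\cup(\Lm+1)$, we may also assume that
$a_0=0$.

Let us check that $\Pi_\nu\ge e^{-o(\lm_\nu)}$. By \eqref{fejer}, the
number $p$ of indices $n\ne\nu$ with $\lm_n\le2\lm_\nu$ is $o(\lm_\nu)$.
The exponents are distinct integers, so the product of the corresponding
factors is at least
$$
\frac{p!}{2^p(5\lm_\nu)^p}\ge\Big(\frac p{10e\lm_\nu}\Big)^p
=e^{-o(\lm_\nu)}.
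$$
The product of the other factors is at least
$\exp(-8\lm_\nu\sum_{\lm_n>2\lm_\nu}1/\lm_n)=e^{-o(\lm_\nu)}$.

Lift $\gamma$ by the logarithm to a curve $K$. Its diameter is at least
$d:=\log q$, and it contains a point $w$ with $|e^w|=qr$. Apply
\eqref{coef} to the partial sums of $f(e^z)$, which converge uniformly on
$K$. We obtain
$$
|a_\nu|r^{\lm_\nu}\le Ce^{o(\lm_\nu)}q^{-\lm_\nu/2}\max_\gamma|f| ,
$$
where $C$ and $o(\lm_\nu)$ depend only on $\Lm$ and $q$. Summation over
$\nu$ gives the inequality. The last assertion follows because
$M(r,f)\to\infty$ for a nonconstant $f$.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{dd}}

(i) Since $(e^{-\lm_iw}F_{i-1}(w))'=-\lm_ie^{-\lm_iw}F_i(w)$, we have
$$
F_{i-1}(z)=e^{-\lm_i(z_1-z)}F_{i-1}(z_1)
+\lm_i\int_z^{z_1}e^{-\lm_i(w-z)}F_i(w)\,dw .
$$
Iterate this identity for $i=n+1,\dots,n'$ and use the description of
\eqref{simplex} as a convolution.

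(ii) Let $w\in\Gamma$, $\tau:=w-z$ and $s:=\Re\tau$. Then
$|\tau|\le s/\kappa$, $|dw|\le ds/\kappa$, and
$\Re(\lm_i\tau)\ge\kappa|\lm_i|s$. So \eqref{simplex} gives
$$
\big|[\lm_i,\dots,\lm_{i+p}](\tau)\big|\le
\kappa^{-p}\big[\kappa|\lm_i|,\dots,\kappa|\lm_{i+p}|\big](s).
$$
For $0<\mu_0\le\dots\le\mu_p$, the convolution formula gives
$$
\int_0^\infty[\mu_0,\dots,\mu_p](s)\,ds=\frac1{\mu_0\cdots\mu_p}
$$
and
$$
[\mu_0,\dots,\mu_p](s)\le
e^{-\mu_0s/2}\Big[\frac{\mu_0}2,\dots,\frac{\mu_p}2\Big](s)
\le\frac{2^pe^{-\mu_0s/2}}{\mu_0\cdots\mu_{p-1}} .
$$
Hence the coefficient of $F_i(z_1)$ in (i) has modulus at most
$(2/\kappa^2)^{i-n}e^{-\kappa|\lm_{n+1}|t/2}$. The integral term has
modulus at most $\kappa^{-2(n'-n)}\max_\Gamma|F_{n'}|$. Adding these bounds
we get (ii).

(iii) Cauchy's inequality gives $|P^{(p)}(z)|\le e^L(n/t)^p$ for $p\le n$.
Therefore
$$
|F_n(z)|\le e^L\prod_{i\le n}\Big(1+\frac n{t|\lm_i|}\Big)
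\le e^L\prod_{i\le n}\frac{R_l}{|\lm_i|}\Big(1+\frac{\eps_l}t\Big).
$$
It remains to use $N(R_l)+n_l\le H^l$. \qed

\subsection{Proof of Theorem \ref{main}}\label{pmain}

We use two known estimates.

{\it Beurling's estimate} \cite[Ch.~III]{GM}. Let a continuum $K$ meet both
$\overline{D_z(r)}$ and $\partial D_z(\rho)$, where $r<\rho$, and let $U$
be a component of $D_z(\rho)\setminus K$. If a continuous subharmonic
function $u\ge0$ vanishes on $K$ and satisfies $u\le L$ in $U$, then
$u\le C_0L\sqrt{r/\rho}$ in $U\cap D_z(r)$. Here $C_0\ge1$ is an absolute
constant.

{\it Hardy's inequality} \cite{An}. Let $\Omega\ne\mathbb C$ be a simply
connected domain, and let $g$ be a Lipschitz function with compact support
in $\Omega$. Then
$\int g^2\dist(\cdot,\partial\Omega)^{-2}\le16\int|\nabla g|^2$.

\medskip
{\bf 1. Reduction to an inductive step.}
Fix $x<x_K$ and $L>\max_K|P|$. A small connected neighborhood of $K$ misses
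$(-\infty,x]$, and $|P|<L$ in it. This neighborhood contains a simple
polygonal arc without horizontal edges which lies in the strip
$|\Im z|\le\delta$ and joins its boundary lines. Dividing $P$ by $L$, we may
therefore assume that $K$ is such an arc and that $|P|<1$ on $K$.

The function $u:=\log^+|P|$ is subharmonic and locally Lipschitz. It
vanishes near $K$, and also in the part of the strip far to the left. For
$|y|<\delta$ let $\ell_y$ be the open horizontal ray which comes from
$-\infty+iy$ and ends at its first meeting with $K$. Put
$V(y):=\sup_{\ell_y}u$. The function $V$ is bounded, and we have to bound
$V(0)$ in terms of $\Lm$ and $\delta$ alone.

Fix the constants
$$
A:=4+2\log\frac2{\kappa^2},\qquad \eta:=\frac{\tan\beta}{30},\qquad
H:=\frac2\omega,\qquad \theta:=\frac1{(8C_0H)^2}.
$$
Here $\omega=\omega(\alpha)\in(0,1)$ is the purely geometric constant from
\eqref{two} below. The spectrum is split as in subsection \ref{split}, with
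this $H$.

\begin{proposition}\label{step}
There is $B=B(\alpha)$ with the following property. Let $k\ge0$ and
$\rho_m:=B\sum_{j=k}^{k+m-1}\tilde\eps_j$. If
$$
|y_0|+10\rho_m<\delta\quad\mbox{and}\quad V(y_0\pm10\rho_m)\le AH^{k+m}
\qquad\mbox{for all }m\ge1,
$$
then $V(y_0)\le AH^k$.
\end{proposition}

The theorem follows from this proposition. Indeed, put
$Y_l:=\delta-10B\sum_{j\ge l}\tilde\eps_j$, so that
$Y_{k+m}=Y_k+10\rho_m$. The assertion
$$
V(y)\le AH^l\quad\mbox{whenever }|y|\le Y_l
$$
holds for all large $l$, because $V$ is bounded. By the proposition and
downward induction it holds for all $l$. By Lemma \ref{groups} there is
$k=k(\Lm,\delta)$ with $Y_k\ge0$, and then $V(0)\le AH^k$.

We turn to the proof of the proposition. After a vertical translation of
$P$, $K$ and the strip, we have $y_0=0$. Write $\ell:=\ell_0$ and
$r:=\theta\rho_1$. The letters $c$ and $C$ denote positive constants which
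depend only on $\alpha$. They do not depend on $B$, which is chosen last.
Lemma \ref{groups} gives $\rho_{m+1}\le4\rho_m$.

\medskip
{\bf 2. The maximum principle and gates.}
Consider the rays $\ell_{\pm10\rho_m}$, the subarc of $K$ between their
ends, and a vertical segment joining the rays far to the left. They bound a
Jordan domain. The maximum principle in this domain gives the following.
\begin{equation}\label{level}
\begin{array}{c}
\mbox{If a path in }\{|\Im z|<10\rho_m\}\setminus K
\mbox{ joins $w$ to $\ell$,}\\
\mbox{then }u(w)\le AH^{k+m}.
\end{array}
\end{equation}

For $x\in\ell$ put
$$
W^\pm(x):=\dist\big(x,K\cap\{\pm\Im z>0\}\big),\qquad
W:=\max(W^+,W^-).
$$
These functions are positive and $1$-Lipschitz. Since $K$ has no horizontal
edges, $\min(W^+,W^-)=\dist(\cdot,K)$.

From $x$ draw one segment into the upper half-plane and one into the lower
half-plane. Choose them to be shorter than $2W(x)$ and to meet $K$ exactly
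at their far ends. We call their union $G(x)$ the {\it gate} at $x$.
Together with a subarc of $K$ it forms a Jordan curve; let $I(x)$ be the
interior of this curve. The ray $\ell$ crosses the curve only at $x$. So
the points of $\ell$ to the right of $x$ belong to $I(x)$, and those to the
left do not. By \eqref{level} and the maximum principle,
\begin{equation}\label{inside}
W(x)\le\rho_m\quad\Longrightarrow\quad u\le AH^{k+m}\ \mbox{ in }I(x).
\end{equation}

\begin{lemma}\label{decay}
Let $x_0<z$ be points of $\ell$ with $W(x_0)\le\rho_m$ and
$\dist(z,K)\ge r$. Then
$$
\max_{|w-z|\le r/2}u(w)\le CH^{k+m}\exp\Big(-c\int_{x_0}^z\frac{dx}{W(x)}\Big).
$$
\end{lemma}

\begin{proof}
Write $\rho:=\rho_m$. Prolong $K$ by two vertical rays going to
$\pm i\infty$, and let $\Omega$ be the simply connected domain to the left
of the resulting curve. Put $d(w):=\dist(w,\partial\Omega)$; then
$d(z)\ge r$. Let $\Phi(w)$ be the infimum of the lengths of paths in
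$\Omega$ from $x_0$ to $w$. Let $O$ be the component of $\{\Phi>4\rho\}$
which contains the far left part of $\ell$. Since $\Phi<2\rho$ on
$G(x_0)\cap\Omega$, the set $O$ meets neither $G(x_0)$ nor $I(x_0)$.

Define $\chi:=1$ in $\Omega\setminus O$ and
$\chi:=\min\{1,(6-\Phi/\rho)_+\}$ in $O$. This function is locally
Lipschitz, $|\nabla\chi|\le1/\rho$, and $\nabla\chi=0$ almost everywhere
outside
$$
E:=O\cap\{5\rho\le\Phi\le6\rho\}.
$$
It vanishes outside the strip and far to the left. As $u$ vanishes near
$K$, the product $\chi u$ has compact support in $\Omega$. By
\eqref{level}, $u\le AH^{k+m}$ on $E$.

Put
$$
\psi(w):=\frac18\inf_\Gamma\int_\Gamma\frac{|d\zeta|}{d(\zeta)},
\qquad \xi:=\chi e^\psi ,
$$
where the infimum is over paths in $\Omega$ from $E$ to $w$. Then $\psi=0$
on $E$ and $|\nabla\psi|\le1/(8d)$. Subharmonicity gives
$\int\nabla u\cdot\nabla(\xi^2u)\le0$, that is,
$\int|\nabla(\xi u)|^2\le\int u^2|\nabla\xi|^2$. By Hardy's inequality,
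$$
\int\frac{\xi^2u^2}{d^2}\le16\int u^2|\nabla\xi|^2
\le\frac{32}{\rho^2}\int_Eu^2+\frac12\int\frac{\xi^2u^2}{d^2}.
$$
The area of $E$ is at most $36\pi\rho^2$, so
$\int\xi^2u^2d^{-2}\le CH^{2(k+m)}$.

We claim that $\chi=1$ in $D_z(3d(z)/4)$. Let $w$ lie in this disk. If
$[z,w]$ misses $G(x_0)$, then $w\in I(x_0)$ and $\chi(w)=1$. Otherwise,
since $d(z)\le z-x_0+\rho$, the part of $[z,w]$ beyond $G(x_0)$ is shorter
than $3\rho$. Then $\Phi(w)<5\rho$, and again $\chi(w)=1$. In the same disk
$\psi\ge\psi(z)-C$ and $d\le2d(z)$. The sub-mean value inequality for $u^2$
now gives
$$
u(w)\le CH^{k+m}e^{-\psi(z)}\qquad\mbox{for }|w-z|\le d(z)/2 .
$$

It remains to estimate $\psi(z)$ from below. Let $\Gamma$ be a path in
$\Omega$ from $E$ to $z$, and let $x_0<x<z$. The path meets $G(x_0)$, so
its length is at least
$$
\max\{3\rho,\ z-x_0-6\rho\}\ge(z-x_0+\rho)/4\ge W(x)/4 .
$$
Moreover, $\Gamma$ comes within $6W(x)$ of $x$. This is clear if $\Gamma$
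meets $G(x)$, so suppose that it does not. Join the far left part of $\ell$
to the initial point of $\Gamma$ by a path in $O$. Since $z\in I(x)$, this
path meets $G(x)$ at some point $s\in O$. The segment $[x,s]$ leaves
$I(x_0)$, so it crosses $G(x_0)$. Thus $\Phi$ increases along it from less
than $2\rho$ to more than $4\rho$, whence $W(x)>\rho$. It follows that
$G(x_0)$ lies within $2W(x)+4\rho<6W(x)$ of $x$, and $\Gamma$ meets
$G(x_0)$.

So the part of $\Gamma$ in $D_x(7W(x))$ has length at least $W(x)/4$. For
$\zeta$ in this disk we have
$W(x)\ge\max\{|x-\Re\zeta|/7,\ d(\zeta)/8\}$. By Fubini's theorem,
$$
\frac14\int_{x_0}^z\frac{dx}{W(x)}\le
\int_\Gamma\int_{\{x:\,|\zeta-x|<7W(x)\}}\frac{dx}{W(x)^2}\,|d\zeta|
\le C\int_\Gamma\frac{|d\zeta|}{d(\zeta)} .
$$
Hence $\psi(z)\ge c\int_{x_0}^zdx/W(x)$.
\end{proof}

\medskip
{\bf 3. A gentle line ending at a high point.}
Call a point $z\in\ell$ {\it high} if
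$$
\dist(z,K)\ge r\qquad\mbox{and}\qquad\max_{|w-z|\le r/2}u(w)\ge AH^k/4 .
$$
By Lemma \ref{decay}, there cannot be many narrow gates in front of a high
point. We use this to approach the point along a line which stays far from
$K$. Put
$$
\sigma_i:=\eps_k+\eps_{k+1}+\dots+\eps_{k+2i-1},\qquad i\ge1 .
$$

\begin{lemma}\label{chain}
Let $z$ be high. There are numbers $r_0,r_1,\ldots>0$ and points
$\zeta_0=z,\zeta_1,\dots$ such that the segments
$S_j:=[\zeta_{j+1},\zeta_j]$ have the following properties.

{\rm(i)} $\Re(\zeta_j-\zeta_{j+1})=r_j/10$, $\ 0.9r_j\le r_{j+1}\le2r_j$,
and $S_j$ is gentle.

{\rm(ii)} $u\le AH^{k+m_j}$ in the $\eta r_j/2$-neighborhood of $S_j$,
where $m_j:=\lfloor j/3\rfloor+1$.

{\rm(iii)} $r_j\ge c_1B\sigma_i/\sqrt i$ whenever $i\ge1$ and $j\ge i-1$.
Here $c_1=c_1(\alpha)>0$.
\end{lemma}

\begin{proof}
Let $s_m$ be the leftmost point $x\le z$ with $W(x)\le\rho_m$; if there is
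no such point, let $s_m:=z$. The sequence $s_m$ is nonincreasing, and
$W>\rho_m$ to the left of $s_m$. If $s_m<z$, then $W(s_m)\le\rho_m$. Since
$z$ is high, Lemma \ref{decay} gives
\begin{equation}\label{time}
T_m:=\int_{s_m}^z\frac{dx}{W(x)}\le Cm .
\end{equation}
Put $x_0:=z$, $r_0:=r$, and for $j\ge1$
$$
x_j:=x_{j-1}-\frac{r_{j-1}}{10},\qquad
r_j:=\min\big\{2r_{j-1},\ W(x_j),\ \rho_{m_j}+(x_j-s_{m_j})_+\big\}.
$$
The last two entries of the minimum are upper bounds for $r_j$ also when
$j=0$. Each of them decreases by at most $r_j/10$ on passing from $j$ to
$j+1$. Hence $r_{j+1}\ge0.9r_j$.

If both $W^\pm(x_j)\ge r_j$, put $\zeta_j:=x_j$. Otherwise exactly one of
these two inequalities holds, and we put $\zeta_j:=x_j\pm i\eta r_j$ with
the corresponding sign. Then $\zeta_0=z$ and
$|\Im(\zeta_j-\zeta_{j+1})|\le3\eta r_j=(r_j/10)\tan\beta$. This proves (i).

(ii) Let $U$ be the neighborhood in question. Since $\eta\le1/30$, it lies
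in $D_{x_j}(r_j/5)$. We check that the segment from $x_j$ to any point of
$U$ misses $K$. This is clear if both $W^\pm(x_j)\ge r_j/5$. Suppose, say,
that $W^-(x_j)<r_j/5$. Then $W^-(x_{j+1})<0.3r_j<r_{j+1}$, so both
$\zeta_j$ and $\zeta_{j+1}$ have imaginary part at least $0.9\eta r_j$.
Thus $U$ lies in the upper half of $D_{x_j}(r_j)$, which is free of $K$.

Now let $m:=m_j$ and $\Delta:=x_j-s_m$. If $\Delta\le4\rho_m$, then
$r_j\le5\rho_m$, and (ii) follows from \eqref{level}. If $\Delta>4\rho_m$,
then $W(s_m)\le\rho_m$ and $r_j/5\le(\rho_m+\Delta)/5<\Delta-2\rho_m$. So
the segments from $x_j$ to $U$ also miss $G(s_m)$. Therefore
$U\subset I(s_m)$, and (ii) follows from \eqref{inside}.

(iii) We first find an integer $C_1=C_1(\alpha)$ such that
\begin{equation}\label{wide}
r_j\ge\rho_m\qquad\mbox{for }j\ge C_1m,\quad m\ge1 .
\end{equation}
Fix $m$, and consider the indices $j\ge3m$ for which $x_j\ge s_m$. For
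such $j$ we have
$$
W(x_j)\le\rho_m+x_j-s_m\le\rho_{m_j}+(x_j-s_{m_j})_+ .
$$
So either $r_j=2r_{j-1}$ or $r_j=W(x_j)$. In the second case the interval
$[x_j,x_{j-1}]$ has length at least $r_j/20$, and $W\le2r_j$ on it. This
interval contributes at least $1/40$ to $T_m$, so the second case occurs at
most $40T_m$ times. Consequently, for these $j$,
$$
2^{j-3m-40T_m}\,0.9^{3m+40T_m}\,r\le r_j\le W(x_j)\le\rho_me^{T_m}
\le4^m\theta^{-1}e^{T_m}r .
$$
In the third inequality we used $|(\log W)'|\le1/W$. By \eqref{time} it
follows that $j\le Cm$.

Thus, from an index $j\le Cm$ on, we have $x_j<s_m$ and $m_j\ge m$, and
hence $r_j\ge\min\{2r_{j-1},\rho_m\}$. At that index
$r_j\ge0.9^{Cm}4^{-m}\theta\rho_m$. After at most $Cm$ further steps $r_j$
reaches $\rho_m$, and it never falls below this value again. This proves
\eqref{wide}.

Let $j\ge i-1$ and $m:=\lceil i/C_1\rceil$. If $j\ge C_1$, then
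\eqref{wide} gives $r_j\ge\rho_m/4$. If $j<C_1$, then $m=1$ and
$r_j\ge0.9^{C_1}\theta\rho_1$. In both cases $r_j\ge c\rho_m$. Finally,
$m\le i$, so each of $\tilde\eps_k,\dots,\tilde\eps_{k+m-1}$ is at least
$(2i)^{-3/2}\sigma_i$. Hence
$\rho_m\ge B(i/C_1)(2i)^{-3/2}\sigma_i$, and (iii) follows.
\end{proof}

For any segments satisfying (i), the lengths and the numbers $r_j$ of four
consecutive ones are comparable. The two-constants theorem and Harnack's
inequality therefore give $\omega=\omega(\alpha)\in(0,1)$ with the following
property. Let $L,\tau\ge0$, and let an entire function $F$ satisfy
$\log|F|\le L$ in the $\eta r_j/4$-neighborhood of $S_j$ for
$J\le j\le J+3$. Then
\begin{equation}\label{two}
\log|F|\le-\tau\ \mbox{ on }S_{J+3}\quad\Longrightarrow\quad
\log|F|\le L-\omega\tau\ \mbox{ on }S_J\cup S_{J+1}\cup S_{J+2}.
\end{equation}

\medskip
{\bf 4. Removing the groups one at a time.}
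The function $F_{n_l}$ is zero for large $l$. We now lower $l$ to $k$ and
keep $F_{n_l}$ small on a part of the line just constructed. Each time a
group is removed by Theorem \ref{dd}(ii), we have to retreat to the left.
Then \eqref{two} lets us advance by three segments. The point is that the
retreats are short on average.

\begin{lemma}\label{small}
If $B=B(\alpha)$ is large enough, then $|F_{n_k}(z)|\le1$ at every high
point $z$.
\end{lemma}

\begin{proof}
Take the segments $S_j$ from Lemma \ref{chain}. Put
$$
M:=3AH^2,\qquad h_i:=H^{k+i}\log(e+i).
$$
Let $B\ge4/(\eta c_1)$. For $i\ge1$ and $j\ge i-1$, Lemma \ref{chain}(iii)
gives $\eps_{k+i}\le i\eta r_j/4$. By Lemma \ref{chain}(ii) and Theorem
\ref{dd}(iii), we have
\begin{equation}\label{apriori}
\log|F_n|\le2AHh_i\qquad(n\le n_{k+i},\quad i-1\le j\le3i)
\end{equation}
in the $\eta r_j/4$-neighborhood of $S_j$.

For $i\ge1$, the length of the $i$-th retreat and the number of segments
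allotted to it are
\begin{gather*}
t_i:=\frac{2(M+2AH)h_i}{\kappa R_{k+i-1}}\le C\eps_{k+i-1}\log(e+i),\\
q_i:=\Big\lceil\frac{10t_i\sqrt i}{c_1B\sigma_i}\Big\rceil .
\end{gather*}
The sum of $\eps_{k+p-1}/\sigma_p$ over any block $2^s\le p<2^{s+1}$ is at
most $1$. Therefore
$$
q_1+\dots+q_i\le i+\frac CB\sum_{2^s\le i}2^{s/2}(s+1)\le2i
$$
if $B$ is large. Put $J_0:=0$ and $J_i:=3i-(q_1+\dots+q_i)$. Then
$i\le J_i\le3i$.

We prove by downward induction on $i$ that
\begin{equation}\label{ind}
\log|F_{n_{k+i}}|\le-Mh_i\quad\mbox{on }S_j\mbox{ for }J_i\le j\le3i .
\end{equation}
For large $i$ the function vanishes identically. Suppose that \eqref{ind}
holds for some $i\ge1$, and put
$$
n:=n_{k+i-1},\qquad n':=n_{k+i},\qquad J':=J_i+q_i=J_{i-1}+3\le3i .
$$
Let $\zeta\in S_j$ with $J'\le j\le3i$. The part of our line from $\zeta$
to $\zeta_{J_i}$ is gentle. By Lemma \ref{chain}(iii), its horizontal
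extent is at least $q_ic_1B\sigma_i/(10\sqrt i)\ge t_i$. We also have
$|\lm_{n+1}|>R_{k+i-1}$ and $n'-n\le H^{k+i}$. So Theorem \ref{dd}(ii),
together with \eqref{apriori} and \eqref{ind}, gives
$$
\log|F_n(\zeta)|\le H^{k+i}\log\frac2{\kappa^2}+\log2-Mh_i\le-(M-A)h_i .
$$
If $n=n'$, this bound follows directly from \eqref{ind}.

Now apply \eqref{two} to $F_n$, with $J=J_{i-1}$ and with the bound
\eqref{apriori}. Since $\omega=2/H$, on $S_j$ for $J_{i-1}\le j<J'$ we get
$$
\log|F_n|\le2AHh_i-\omega(M-A)h_i\le-Mh_i/H\le-Mh_{i-1}.
$$
Also $(M-A)h_i\ge Mh_{i-1}$. Hence \eqref{ind} holds for $i-1$. The case
$i=0$ proves the lemma, because $z\in S_0$.
\end{proof}

\medskip
{\bf 5. End of the proof of Proposition \ref{step}.}
Choose $B$ as in Lemma \ref{small} and with $B\ge1/\theta$, so that
$r\ge\eps_k$. Suppose that $u(z_0)>AH^k$ at some $z_0\in\ell$.

Let $x\in\ell$ and $\dist(x,K)\le r$. Beurling's estimate in $D_x(\rho_1)$
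and \eqref{level} with $m=1$ give
$$
u\le C_0AH^{k+1}\sqrt\theta=AH^k/8\quad\mbox{in }D_x(\dist(x,K)).
$$
In particular, $\dist(z_0,K)>r$. Move from $z_0$ to the right until the
distance to $K$ first equals $r$. On the way, the continuous function
$x\mapsto\max_{|w-x|\le r/2}u(w)$ falls from above $AH^k$ to at most
$AH^k/8$. Let $z_1$ be the first point where it equals $AH^k/4$.

All points of $[z_0,z_1]$ are high, so $|F_{n_k}|\le1$ on this segment by
Lemma \ref{small}. If $n_k=0$, this already contradicts the choice of
$z_0$. Otherwise Theorem \ref{dd}(iii) gives
$$
\log|F_n(z_1)|\le AH^k/4+2H^k\qquad\mbox{for }n\le n_k .
$$
By Theorem \ref{dd}(ii) with $n=0$ and $n'=n_k$,
$$
u(z_0)\le H^k\Big(\log\frac2{\kappa^2}+\frac A4+3\Big)<AH^k ,
$$
which is again a contradiction. This completes the proofs of Proposition
\ref{step} and Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{arc}}

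Let $L>\max_K|P|$. Some point of $K$ is at distance at least $d/2$ from
$w$. Hence there is a polygonal arc $K'\subset\overline{D_w(d/2)}$ on which
$|P|<L$ and which joins $w$ to a point $w'$ with $|w'-w|=d/2$. For at least
one $\varphi\in\{0,\beta\}$ we have
$$
\big|\Im\big(e^{-i\varphi}(w'-w)\big)\big|\ge\frac d2\sin\frac\beta2
=:2\delta .
$$
The sequence $e^{i\varphi}\Lm$ satisfies \eqref{Lm} with $\alpha+\beta$ in
place of $\alpha$. Apply Theorem \ref{main} to the function
$z\mapsto P((w+w')/2+e^{i\varphi}z)$. We obtain a point $w''\in K'$ such
that
$$
|P(w''-e^{i\varphi}t)|\le C(\Lm,d)\,L\qquad\mbox{for }t\ge0 .
$$
Put $\mu_n:=1+e^{i\varphi}\lm_n$. Then the function
$$
e^{-t}P(w''-e^{i\varphi}t)=\sum_n a_ne^{\lm_nw''}e^{-\mu_nt}
$$
has norm at most $C(\Lm,d)L$ in $L^2(0,\infty)$. By the classical formula
from the proof of M\"untz's theorem, the distance in this space from
$e^{-\mu_\nu t}$ to the span of the other exponentials equals
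$$
(2\Re\mu_\nu)^{-1/2}\prod_{n\ne\nu}
\Big|\frac{\mu_n-\mu_\nu}{\mu_n+\bar\mu_\nu}\Big|
\ge(2+2|\lm_\nu|)^{-1/2}\,\Pi_\nu .
$$
This bounds $|a_\nu e^{\lm_\nu w''}|$. Since $|w''-w|\le d/2$, we get
\eqref{coef} by letting $L\to\max_K|P|$.

Inequality \eqref{coef} shows that the family is minimal in $C(K)$. It
remains minimal after one more positive exponent is added to $\Lm$.
Therefore it is incomplete. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, {\it Lectures on Exponential Decay of Solutions of
Second-Order Elliptic Equations}, Princeton Univ. Press, 1982.

\bibitem{An} A.~Ancona, On strong barriers and an inequality of Hardy for
domains in $\mathbb R^n$, {\it J. London Math. Soc.} (2) {\bf 34} (1986),
274--290.

\bibitem{AI} S.~A.~Avdonin and S.~A.~Ivanov, Exponential Riesz bases of
subspaces and divided differences, {\it St.~Petersburg Math. J.} {\bf 13}
(2002), 339--351.

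\bibitem{B} B.~Berndtsson, A note on Pavlov--Korevaar--Dixon interpolation,
{\it Indag. Math.} {\bf 40} (1978), 409--414.

\bibitem{Dom} Y.~Domar, On the existence of a largest subharmonic minorant
of a given function, {\it Ark. Mat.} {\bf 3} (1958), 429--440.

\bibitem{G} A.~M.~Gaisin, Solution of the P\'olya problem, {\it Sb. Math.}
{\bf 193} (2002), 825--845.

\bibitem{GM} J.~B.~Garnett and D.~E.~Marshall, {\it Harmonic Measure},
Cambridge Univ. Press, 2005.

\bibitem{HL} W.~K.~Hayman and E.~F.~Lingham, {\it Research Problems in
Function Theory}, Springer, 2019; arXiv:1809.07200.

\bibitem{HW} I.~I.~Hirschman and D.~V.~Widder, {\it The Convolution
Transform}, Princeton Univ. Press, 1955.

\bibitem{Kor} J.~Korevaar, M\"untz-type theorems for arcs and for
$\mathbb R^n$, in {\it Second Edmonton Conference on Approximation Theory},
CMS Conf. Proc. {\bf 3}, 1983, 199--225.

\bibitem{KD} J.~Korevaar and M.~Dixon, Interpolation, strongly nonspanning
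powers and Macintyre exponents, {\it Indag. Math.} {\bf 40} (1978),
243--258.

\bibitem{KD2} J.~Korevaar and M.~Dixon, Nonspanning sets of exponentials on
curves, {\it Acta Math. Acad. Sci. Hungar.} {\bf 33} (1979), 89--100.

\bibitem{Kov} T.~K\"ovari, On the asymptotic paths of entire functions with
gap power series, {\it J. Analyse Math.} {\bf 15} (1965), 281--286.

\bibitem{Mac} A.~J.~Macintyre, Asymptotic paths of integral functions with
gap power series, {\it Proc. London Math. Soc.} (3) {\bf 2} (1952),
286--296.

\bibitem{MS} P.~Malliavin and J.~A.~Siddiqi, Approximation polynomiale sur
un arc analytique dans le plan complexe, {\it C. R. Acad. Sci. Paris}
{\bf 273} (1971), 105--108.

\bibitem{Murai} T.~Murai, The deficiency of entire functions with Fej\'er
gaps, {\it Ann. Inst. Fourier} {\bf 33} (1983), no.~3, 39--58.

\bibitem{Pav} A.~I.~Pavlov, Growth along curves of entire functions given
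by gap power series, {\it Sibirsk. Mat. Zh.} {\bf 13} (1972), 1169--1181.

\bibitem{Z} R.~L.~Zeinstra, Zeros and regular growth of Laplace transforms
along curves, {\it J. Reine Angew. Math.} {\bf 424} (1992), 1--15.

\end{thebibliography}
\end{document}
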